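\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\covol}{covol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A Product Formula for the Faltings Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable Faltings height of every abelian variety over a number field is given by a product formula in its complex and $p$-adic periods. The archimedean terms are covolumes of period lattices. The $p$-adic terms are transfinite diameters of the lattices of Hodge--Tate periods. This yields an exact formula for the change of height under any isogeny, with no hypothesis of complex multiplication, and a Colmez-type formula for every lattice in every CM algebra. The method also gives the optimal bound for the cokernel of the Hodge--Tate map of a $p$-divisible group.
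\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper expresses the Faltings height of an arbitrary abelian variety through its periods alone. At an archimedean place the height is defined by periods from the start, since it measures the covolume of a lattice. At a finite place it is defined by the N\'eron model. We show that the finite places can be treated like the infinite ones. The Hodge--Tate periods form a compact subgroup of a $\CC_p$-vector space, and the local contribution to the height is the transfinite diameter of that subgroup. In particular we compute exactly how the height varies in any isogeny class.

Faltings \cite{Faltings} expressed this variation through the module of differentials of the kernel of the isogeny, and the difficulty has always been to evaluate that module. For elliptic curves it was studied by Nakkajima and Taguchi \cite{NT} in the CM case and by Szpiro and Ullmo \cite{SU} otherwise. Autissier \cite{Autissier} computed averages over Hecke orbits in higher dimension, assuming ordinary reduction. Mocz \cite{Mocz} used Kisin modules to study CM isogeny classes, obtaining a Northcott property and formulas for certain surfaces. She points out that an exact computation without complex multiplication was out of reach. Kisin and Mocz \cite{KM} extended the Northcott property to isogeny classes satisfying the Mumford--Tate conjecture. In general, Fargues' bound on the Hodge--Tate map \cite{Fargues} determines the contribution of $p$ from the periods up to an error of order $(\log p)/p$. Our formula removes this error.

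To state it, let $A$ be an abelian variety of dimension $g$ with semi-stable reduction over a number field $K$, and put $W=H^0(A,\Omega^1_A)$. For $\sigma:K\hookrightarrow\CC$, let
$$\Lambda_\sigma(A)\subset W\otimes_\sigma\CC$$
be the image of $H^1(A_\sigma(\CC),\ZZ(1))$ under projection to the $(1,0)$-part. For $\sigma:K\hookrightarrow\CC_p$, let
$$\Lambda_\sigma(A)\subset W\otimes_\sigma\CC_p$$
be the image of $H^1_{\text{\'et}}(A_\sigma,\ZZ_p(1))$ under the Hodge--Tate map. This is a $\ZZ_p$-module of rank between $g$ and $2g$, and it has no covolume in the usual sense.

We measure it as follows. Let $\Lambda$ be a compact subset of a $\CC_p$-vector space of dimension $d$, and let $s$ be a nonzero element of the top exterior power. Take coordinates with respect to a basis whose exterior product is $s$. For $n\ge1$ there are $N_n=\binom{n+d}{d}$ monomials $z^I$ of degree $|I|\le n$. With $|p|=1/p$, put
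\begin{equation}\label{capdef}
V_n(\Lambda,s)=\max_{\lambda_1,\dots,\lambda_{N_n}\in\Lambda}\bigl|\det(\lambda_j^I)_{I,j}\bigr|,
\qquad
\capa_n(\Lambda,s)=V_n(\Lambda,s)^{\frac{d+1}{nN_n}}.
\end{equation}
The \emph{capacity} is $\capa(\Lambda,s)=\lim_n\capa_n(\Lambda,s)$. It is the $d$-th power of the Fekete--Leja transfinite diameter; see \cite{Zaharjuta} for the complex theory. Our proofs show that the limit exists wherever we use it. At a complex place, $\covol(\Lambda,s)$ denotes the Lebesgue covolume in the same kind of coordinates.

\begin{thm}[Product Formula]\label{product}
For every nonzero $s\in\bigwedge^gW$,
\begin{align*}
[K:\QQ]\,\hF(A)={}&\sum_{\sigma:K\hookrightarrow\CC}\frac12\log\Bigl(\pi^{-g}\covol(\Lambda_\sigma(A),s)\Bigr)\\
&+\sum_p\sum_{\sigma:K\hookrightarrow\CC_p}\log\Bigl(p^{\frac{g}{p-1}}\capa(\Lambda_\sigma(A),s)\Bigr),
\end{align*}
and all but finitely many terms are zero.
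\end{thm}

The normalizing factor $p^{g/(p-1)}$ is the same for ordinary, supersingular and bad reduction, and it does not depend on the ramification of $K$. The idea of combining complex and $p$-adic periods in one product is due to Colmez \cite{Colmez}, who did so for CM abelian varieties.

A ratio of two capacities in the same vector space does not depend on $s$, so we omit $s$ from such ratios.

\begin{thm}[Isogeny Formula]\label{isogeny}
For every isogeny $\phi:A\to B$ over $K$,
$$\hF(B)=\hF(A)+\frac12\log\deg\phi-\frac1{[K:\QQ]}\sum_{p\mid\deg\phi}\ \sum_{\sigma:K\hookrightarrow\CC_p}\log\frac{\capa\Lambda_\sigma(A)}{\capa\phi^*\Lambda_\sigma(B)}.$$
\end{thm}

Each term involves only two lattices in \'etale cohomology and the Hodge--Tate filtration. No integral model or finite flat group scheme appears.

When $A$ has complex multiplication the periods cancel from these ratios, and the result becomes elementary. Let $E$ be a CM algebra of degree $2g$ with CM type $\Phi$, and let $M\subset\CC$ be a number field containing $\varphi(E)$ for all $\varphi\in\Phi$. For a lattice $L\subset E$, put $A_L=\CC^g/\Phi(L)$ and $L_p=L\otimes\ZZ_p$, and let $L^*$ be the dual of $L$ for the trace form. Every CM abelian variety has the form $A_L$. Let $\mathfrak v_n(L)$ be the fractional ideal of $M$ generated by all the determinants $\det(\Phi(x_j)^I)_{|I|\le n,\,j\le N_n}$ with $x_j\in L$, and put
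$$\delta_n(L)=\frac{g+1}{nN_n}\cdot\frac{\log\mathrm{Nm}\,\mathfrak v_n(L)}{[M:\QQ]}.$$
These ideals are several-variable analogues of products of Bhargava factorials \cite{Bhargava,Evrard}.

\begin{thm}[Colmez-Type Formula for All Orders]\label{CM}
For all lattices $L'\subseteq L$ in $E$,
$$\hF(A_L)=\hF(A_{L'})+\frac12\log[L:L']-\lim_{n\to\infty}\bigl(\delta_n(L^*)-\delta_n(L'^*)\bigr).$$
The $n$-th term differs from the limit by at most $\frac{4g(g+1)}{n}\sum_{p\mid[L:L']}\log(pn)$.
\end{thm}

One may take for $L'$ an ideal of the maximal order. The height of $A_{L'}$ is then the subject of the Colmez conjecture. Every case of that conjecture therefore extends to all orders and all lattices. This applies, for instance, to the abelian case \cite{Colmez,Obus} and to the average over CM types \cite{AGHM,YZ}.

All three theorems come from one local statement. Let $\OO$ be the ring of integers of $\CC_p$. Let $G$ be a connected $p$-divisible group over $\OO$ of dimension $d\ge1$ and height $h$, and let $\omega_G$ be its module of invariant differentials. Let $\Lambda_G\subset\omega_G$ be the group of forms $d\chi/\chi$ with $\chi\in\Hom(G,\widehat{\mathbb G}_m)$. For a polynomial function $P$ on $\omega_G\otimes\CC_p$ and a bounded subset $S$, write $\|P\|_S=\sup_S|P|$.

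\begin{thm}\label{local}
\begin{enumerate}
\item If $s$ generates $\bigwedge^d\omega_G$, then $\capa(\Lambda_G,s)=p^{-d/(p-1)}$. More precisely, for all $n\ge1$,
$$\Bigl|\log\capa_n(\Lambda_G,s)+\frac{d\log p}{p-1}\Bigr|\le\frac{(d+1)h\log(pn)}{n}.$$
\item For every linear form $\ell$ on $\omega_G\otimes\CC_p$,
$$\|\ell\|_{\omega_G}=p^{\frac1{p-1}}\lim_{n\to\infty}\ \inf_{\deg Q<n}\|\ell^n+Q\|_{\Lambda_G}^{1/n}.$$
\item The module $\omega_G/\OO\Lambda_G$ is killed by $p^\kappa$, where $\kappa=\frac1{p-1}-\frac1{p^h-1}$. For each $h$ this exponent is optimal.
\end{enumerate}
\end{thm}

Scholze and Weinstein \cite{SW} proved that $G$ is determined by its Hodge--Tate periods. Part (2) says how to read off the lattice $\omega_G$ from them. Part (3) sharpens the exponent $1/(p-1)$ of \cite{Fargues}. The theorem also has a consequence in $p$-adic potential theory whose statement mentions no group schemes.

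\begin{cor}\label{rational}
Every finitely generated $\ZZ_p$-submodule of $\CC_p^d$ that spans $\CC_p^d$ has transfinite diameter in $p^\QQ$.
\end{cor}

The proof rests on showing that the Taylor coefficients of the characters of $G$ form an almost orthonormal basis of the polynomial functions on $\Lambda_G$, with a loss that is only polynomial in the degree. For $\widehat{\mathbb G}_m$ these coefficients are Mahler's binomial polynomials, whose analytic properties go back to Amice \cite{Amice}. For Lubin--Tate groups they were studied by Schneider and Teitelbaum \cite{ST} and by Bannai and Kobayashi \cite{BK}. In that case Theorem \ref{local}(1) amounts to the known valuation of the Lubin--Tate period. We borrow from this Fourier theory the device of decomposing a function along torsion points. A rigid-analytic Fourier theory for general $p$-divisible groups is developed in \cite{GHH}. We are not aware of an earlier version of Theorem \ref{local} in higher dimension, or of its application to heights.

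Two limits of these results should be stated. We prove no new case of the Colmez conjecture for maximal orders and no new finiteness theorem. Also, for $g\ge2$ our local terms are limits with an explicit error, and we do not give closed Euler factors for them. In the CM case a finite computation determines them exactly (Remark \ref{finite}).

The paper is arranged as follows. Section 2 fixes the normalization of the height and treats the archimedean places. Section 3 contains three elementary lemmas on capacity, and Section 4 recalls the Hodge--Tate map. Section 5 is the core of the paper and proves Theorem \ref{local}. Section 6 deduces the global theorems and recovers the formula of Nakkajima and Taguchi as an example.

\section{Faltings height}

\subsection{Semi-stable Faltings height}
Let $\mathcal A/\OO_K$ be the N\'eron model of $A$, and let $\omega_{\mathcal A}\subset\bigwedge^gW$ be the module of its invariant $g$-forms. For $\sigma:K\hookrightarrow\CC_p$, let $\|\cdot\|_\sigma$ be the norm on $\bigwedge^gW\otimes_\sigma\CC_p$ with unit ball $\omega_{\mathcal A}\otimes_\sigma\OO$. For $\sigma:K\hookrightarrow\CC$, put
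$$\|s\|_\sigma^2=\frac1{(2\pi)^g}\Bigl|\int_{A_\sigma(\CC)}s\wedge\bar s\Bigr|.$$
The stable Faltings height is defined by
\begin{equation}\label{height}
[K:\QQ]\,\hF(A)=-\sum_{\sigma:K\hookrightarrow\CC}\log\|s\|_\sigma-\sum_p\sum_{\sigma:K\hookrightarrow\CC_p}\log\|s\|_\sigma
\end{equation}
for any nonzero $s\in\bigwedge^gW$. Almost all terms vanish. This is the normalization of \cite{Mocz}.

\subsection{The archimedean terms}

\begin{lem}\label{arch}
For $\sigma:K\hookrightarrow\CC$ we have $\|s\|_\sigma^{-2}=\pi^{-g}\covol(\Lambda_\sigma(A),s)$.
\end{lem}
\begin{proof}
Write $A_\sigma(\CC)=\CC^g/\Pi$ with $s=dw_1\wedge\dots\wedge dw_g$. Then $\|s\|_\sigma^2=\pi^{-g}\covol(\Pi)$. A form $\eta=\sum z_i\,dw_i$ lies in $\Lambda_\sigma(A)$ exactly when $\eta-\bar\eta$ has periods in $2\pi i\ZZ$. This means that $\mathrm{Im}\sum z_iw_i\in\pi\ZZ$ for all $w\in\Pi$. The real pairing $\mathrm{Im}\sum z_iw_i$ has determinant $\pm1$, so $\covol(\Lambda_\sigma(A),s)\covol(\Pi)=\pi^{2g}$.
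\end{proof}

\section{Capacity}

\subsection{Change of coordinates}
The multi-indices with $|I|\le n$ correspond to the $(d+1)$-tuples of nonnegative integers with sum $n$. By symmetry,
\begin{equation}\label{mean}
\sum_{|I|\le n}|I|=\frac{d}{d+1}\,nN_n.
\end{equation}

\begin{lem}\label{scaling}
The number $\capa_n(\Lambda,s)$ depends on the chosen basis only through $s$. For a linear automorphism $u$ and a scalar $c\ne0$,
$$\capa_n(u\Lambda,s)=|\det u|\capa_n(\Lambda,s),\qquad\capa_n(\Lambda,cs)=|c|^{-1}\capa_n(\Lambda,s).$$
\end{lem}
\begin{proof}
The determinant of the substitution $z\mapsto uz$ on polynomials of degree at most $n$ is an algebraic character of $\mathrm{GL}_d$, hence a power of $\det u$. Taking $u$ scalar and using \eqref{mean}, we find that the exponent is $nN_n/(d+1)$. All the assertions follow.
\end{proof}

\subsection{Polynomials on a compact subgroup}
For the rest of this section, $\Lambda\subset\CC_p^d$ is a finitely generated $\ZZ_p$-module that spans $\CC_p^d$, and $s$ is the exterior product of the standard basis. Since $\OO$ is a valuation ring, the module $\OO\Lambda$ has an $\OO$-basis $\lambda_1,\dots,\lambda_d$ consisting of elements of $\Lambda$.

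\begin{lem}\label{regular}
Let $P$ be a polynomial of degree at most $n$, where $n\ge1$, and put $j=\lfloor\log_pn\rfloor$. Then $|P|\le\|P\|_\Lambda$ on $\Lambda+p^j\OO\Lambda$.
\end{lem}
\begin{proof}
Fix $\lambda\in\Lambda$ and expand
$$P\Bigl(\lambda+\sum_iw_i\lambda_i\Bigr)=\sum_{|m|\le n}c_m\prod_i\binom{w_i}{m_i}.$$
Each $c_m$ is an iterated difference of values of $P$ on $\Lambda$, so $|c_m|\le\|P\|_\Lambda$. If $w\in p^j\OO$, then $|w|\le|k|$ for every integer $1\le k\le n$. Hence for $1\le r\le n$,
$$\binom wr=\frac wr\prod_{k=1}^{r-1}\Bigl(\frac wk-1\Bigr)\in\OO.\qedhere$$
\end{proof}

\begin{lem}\label{vandermonde}
For $|I|\le n$, let $P_I$ be $z^I/I!$ plus terms of lower degree. Suppose that for some $B\ge1$ and all $c_I\in\CC_p$,
$$B^{-1}\max_I|c_I|\le\Bigl\|\sum_Ic_IP_I\Bigr\|_\Lambda\le\max_I|c_I|.$$
Then $B^{-N_n}\le V_n(\Lambda,s)\big/\prod_{|I|\le n}|I!|\le1$.
\end{lem}
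\begin{proof}
The middle quantity is the maximum of $|\det(P_I(x_j))|$ over $x_1,\dots,x_{N_n}\in\Lambda$. It is at most $1$ because the entries lie in $\OO$. It is nonzero because the $P_I$ are linearly independent as functions on $\Lambda$.

Choose points $x_j$ attaining the maximum. Let $Q_j(z)$ be the determinant with $x_j$ replaced by $z$, divided by the determinant itself. By maximality $\|Q_j\|_\Lambda\le1$, so $Q_j=\sum_Im_{jI}P_I$ with $|m_{jI}|\le B$. Since $Q_j(x_k)=\delta_{jk}$, the matrix $(m_{jI})$ is the inverse of $(P_I(x_k))$. Its determinant has absolute value at most $B^{N_n}$.
\end{proof}

\begin{rem}
For $d=1$ the transfinite diameter is the logarithmic capacity. The Haar probability measure of $\Lambda$ has constant potential on $\Lambda$, so it is the equilibrium measure \cite[Chapter 4]{Rumely}. Hence
\begin{equation}\label{dimone}
\log\capa(\Lambda,s)=\int_\Lambda\log|z|\,dz.
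\end{equation}
We use this only in examples.
\end{rem}

\section{Integral $p$-adic Hodge Theory}

\subsection{Characters of $p$-divisible groups}\label{facts}
Let $G$ be as in Theorem \ref{local}. We regard it as a formal group with coordinate ring $R=\OO[[X_1,\dots,X_d]]$. Put $T=\Hom(G,\widehat{\mathbb G}_m)$, and write $\chi_t\in R^\times$ for the character indexed by $t\in T$. The \emph{Hodge--Tate map} is
$$\alpha:T\longrightarrow\omega_G,\qquad\alpha(t)=d\chi_t/\chi_t,$$
so that $\Lambda_G=\alpha(T)$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] The ring $R$ is free of rank $p^{kh}$ over its subring $[p^k]^*R$, and the group $G[p^k](\OO)$ has $p^{kh}$ elements.
\item[(F2)] Cartier duality identifies $T$ with $\Hom(T_pG,\ZZ_p(1))$. Thus $T$ is free of rank $h$ over $\ZZ_p$, and $T/p^kT$ is the character group of $G[p^k](\OO)$.
\item[(F3)] The group $\Lambda_G$ spans $\omega_G\otimes\CC_p$. In particular $d\le h$.
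\end{enumerate}
When $G$ is defined over the integers of a finite extension of $\QQ_p$, these are in Tate's paper \cite{Tate}, and that case suffices for Theorems \ref{product}--\ref{CM}. For general $G$ see \cite{Messing} and \cite{Fargues}.

\subsection{Abelian varieties}\label{abelian}
Fix $\sigma:K\hookrightarrow\CC_p$, and let $G$ be the formal completion of $\mathcal A\otimes_\sigma\OO$ along the identity section. Since the reduction is semi-stable, $G$ is a connected $p$-divisible group of dimension $g$ and height at most $2g$, and
$$\omega_G\otimes\CC_p=W\otimes_\sigma\CC_p,\qquad\textstyle\bigwedge^g\omega_G=\omega_{\mathcal A}\otimes_\sigma\OO.$$
The Hodge--Tate map of $A_\sigma$ is the composite
$$H^1_{\text{\'et}}(A_\sigma,\ZZ_p(1))=\Hom(T_pA_\sigma,\ZZ_p(1))\longrightarrow\Hom(T_pG,\ZZ_p(1))\xrightarrow{\ \alpha\ }W\otimes_\sigma\CC_p.$$
For good reduction this is Tate's construction, and the semi-stable case follows by Raynaud's uniformization; see also \cite{Coleman}. The proofs below use only this description. The map is functorial in $A$ by the N\'eron mapping property.

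The torsion points of $G$ form a divisible subgroup of $A_\sigma(\CC_p)$, so $T_pG$ is a direct summand of $T_pA_\sigma$. The first arrow is therefore surjective, and
\begin{equation}\label{same}
\Lambda_\sigma(A)=\Lambda_G.
\end{equation}

\section{Differential Computations}

\subsection{Invariant differential operators}
Keep the notation of Section \ref{facts} and write $\Lambda=\Lambda_G$. Let $\partial_1,\dots,\partial_d$ be the invariant derivations of $R$ that agree with $\partial/\partial X_1,\dots,\partial/\partial X_d$ at the origin. They commute and form a basis of $\mathrm{Lie}(G)$. They therefore give coordinates $z_1,\dots,z_d$ that identify $\omega_G$ with $\OO^d$. For $t\in T$, $f\in R$ and $m\in\ZZ$ we have
\begin{equation}\label{rules}
\partial_i\chi_t=z_i(\alpha(t))\,\chi_t,\qquad\partial_i(f\circ[m])=m\,(\partial_if)\circ[m].
\end{equation}
To a polynomial $P\in\CC_p[z_1,\dots,z_d]$ we attach the functional
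$$D_P(f)=\bigl(P(\partial_1,\dots,\partial_d)f\bigr)(0).$$
By \eqref{rules}, $D_P(\chi_t)=P(\alpha(t))$.

Each $\partial_i$ lowers the order of vanishing at the origin by at most one, and acts as $\partial/\partial X_i$ on leading forms. So $(\partial^JX^I)(0)$ is zero when $|J|<|I|$, and equals $I!\,\delta_{IJ}$ when $|J|=|I|$. It follows that $P\mapsto D_P$ identifies the polynomials of degree at most $n$ with $\Hom_\OO(R/(X)^{n+1},\CC_p)$.

Let $P_I$ be the polynomial for which $D_{P_I}(f)$ is the coefficient of $X^I$ in $f$. By the preceding paragraph,
\begin{equation}\label{leading}
P_I=\frac{z^I}{I!}+\text{terms of lower degree}.
\end{equation}
Taking $f=\chi_t$ gives
\begin{equation}\label{taylor}
\chi_t=\sum_IP_I(\alpha(t))\,X^I.
\end{equation}

\subsection{An almost orthonormal basis}
By (F3) there is an integer $b\ge0$ with $p^b\omega_G\subseteq\OO\Lambda$.

\begin{prop}\label{key}
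Let $n\ge1$ and $P=\sum_{|I|\le n}c_IP_I$. Then
$$(p^bn)^{-h}\max_I|c_I|\le\|P\|_\Lambda\le\max_I|c_I|.$$
\end{prop}
\begin{proof}
Since $\chi_t\in R$, equation \eqref{taylor} shows that $\|P_I\|_\Lambda\le1$. This is the upper bound.

For the lower bound, note that $c_I=D_P(X^I)$. It is therefore enough to prove
\begin{equation}\label{goal}
|D_P(f)|\le(p^bn)^h\,\|P\|_\Lambda\qquad\text{for all }f\in R.
\end{equation}
Put $k=b+\lfloor\log_pn\rfloor$ and $H=G[p^k](\OO)$. Each $u\in H$ acts on $R$ by a translation $\tau_u$. This action is faithful and fixes $R'=[p^k]^*R$. By (F1), the order of $H$ is the degree of $\mathrm{Frac}(R)$ over $\mathrm{Frac}(R')$, so the fixed field of $H$ is $\mathrm{Frac}(R')$. As $R$ is free over $R'$, we have $R\cap\mathrm{Frac}(R')=R'$. Hence $R^H=R'$.

Let $a$ run through a set of representatives of $T/p^kT$. For each $a$ there is then an element $f_a\in R$ with
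$$\sum_{u\in H}\tau_u(\chi_a^{-1}f)=f_a\circ[p^k].$$
We have $\tau_u\chi_a=\chi_a(u)\chi_a$. By (F2) and the orthogonality of characters,
$$\sum_a\chi_a\cdot(f_a\circ[p^k])=\sum_{u\in H}\Bigl(\sum_a\chi_a(u)^{-1}\Bigr)\tau_uf=p^{kh}f.$$
Apply $D_P$ to this identity and use \eqref{rules}. We obtain
\begin{equation}\label{decomp}
p^{kh}D_P(f)=\sum_aD_{Q_a}(f_a),\qquad\text{where }Q_a(z)=P\bigl(\alpha(a)+p^kz\bigr).
\end{equation}

By the choice of $k$ we have $p^k\OO^d\subseteq p^{\lfloor\log_pn\rfloor}\OO\Lambda$. So Lemma \ref{regular} gives $|Q_a|\le\|P\|_\Lambda$ on $\OO^d$. The supremum of a polynomial on $\OO^d$ is the largest absolute value of its coefficients. Thus every coefficient of $Q_a$ has absolute value at most $\|P\|_\Lambda$.

The $\partial_i$ preserve $R$, so $(\partial^Jf_a)(0)\in\OO$ for all $J$. Hence $|D_{Q_a}(f_a)|\le\|P\|_\Lambda$, and \eqref{decomp} gives $|D_P(f)|\le p^{kh}\|P\|_\Lambda$. Since $p^k\le p^bn$, this proves \eqref{goal}.
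\end{proof}

\subsection{The Hodge bundle from the periods}

\begin{proof}[Proof of Theorem \ref{local}]
We prove (2), then (3), then (1).

(2) Write $\ell=\sum a_iz_i$, so that $\|\ell\|_{\omega_G}=\max|a_i|$. By \eqref{leading}, the polynomials $\ell^n+Q$ with $\deg Q<n$ are exactly the sums $\sum_{|I|\le n}c_IP_I$ with $c_I=n!\,a^I$ for $|I|=n$. Proposition \ref{key} gives
$$(p^bn)^{-h}\,|n!|\,\|\ell\|_{\omega_G}^n\le\inf_{\deg Q<n}\|\ell^n+Q\|_\Lambda\le|n!|\,\|\ell\|_{\omega_G}^n.$$
Take $n$-th roots and use $|n!|^{1/n}\to p^{-1/(p-1)}$.

(3) Let $n=p^{kh}$, and consider $\prod_a\bigl(\ell-\ell(\alpha(a))\bigr)$, where $a$ runs through representatives of $T/p^kT$. This polynomial has the form $\ell^n+Q$ with $\deg Q<n$. For $t\in T$ and $1\le j\le k$, exactly $np^{-jh}$ of the differences $t-a$ lie in $p^jT$. So the value of the polynomial at $\alpha(t)$ has absolute value at most
$$\|\ell\|_\Lambda^n\cdot p^{-n(p^{-h}+\dots+p^{-kh})}.$$
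Letting $k\to\infty$ in (2), we get $\|\ell\|_{\omega_G}\le p^\kappa\|\ell\|_\Lambda$. Applied to the coordinate functions of a basis of $\OO\Lambda$, this says that $p^\kappa\omega_G\subseteq\OO\Lambda$.

(1) Since $\kappa\le1$, we may now take $b=1$. By Proposition \ref{key} and Lemma \ref{vandermonde},
$$-N_nh\log(pn)\le\log V_n(\Lambda,s)-\sum_{|I|\le n}\log|I!|\le0.$$
An integer $m\le n$ has at most $1+\log_pn$ digits in base $p$. Legendre's formula for the valuation of a factorial therefore gives
$$0\le\log|I!|+\frac{|I|\log p}{p-1}\le d\log(pn)\qquad(|I|\le n).$$
Sum over $I$, and use \eqref{mean} and $d\le h$. This gives
$$\Bigl|\log V_n(\Lambda,s)+\frac{d\,nN_n}{d+1}\cdot\frac{\log p}{p-1}\Bigr|\le N_nh\log(pn).$$
Multiplying by $(d+1)/(nN_n)$ proves (1).

It remains to check that $\kappa$ is optimal. Let $G$ be a Lubin--Tate group for the unramified extension of $\QQ_p$ of degree $h$, with ring of integers $\ZZ_{p^h}$. Then $\Lambda=\Omega\,\ZZ_{p^h}$ for some $\Omega\in\OO$. By \eqref{dimone} its capacity is $|\Omega|\,p^{-1/(p^h-1)}$, so (1) gives $|\Omega|=p^{-\kappa}$.
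\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
By \cite[Theorem B]{SW}, the functor $G\mapsto(T_pG,\mathrm{Lie}(G)\otimes\CC_p)$ is an equivalence from $p$-divisible groups over $\OO$ to pairs $(U,F)$, where $U$ is a finite free $\ZZ_p$-module and $F\subseteq U\otimes\CC_p(-1)$ is a subspace. Dually, every surjection $T\otimes\CC_p\to\CC_p^d$, with $T$ finite free over $\ZZ_p$, is the Hodge--Tate map of some $G$.

Let $\Lambda$ be the given module. Apply this with $T=\Lambda$ and the map induced by the inclusion. Characters of an \'etale quotient of $G$ are killed by $\alpha$, and here $\alpha$ is injective, so $G$ is connected. We thus have an isomorphism $\omega_G\otimes\CC_p\simeq\CC_p^d$ carrying $\Lambda_G$ to $\Lambda$. By Theorem \ref{local}(1) and Lemma \ref{scaling}, the capacity of $\Lambda$ lies in $p^{-d/(p-1)}|\CC_p^\times|=p^\QQ$.
\end{proof}

\section{Main Theorems}

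\subsection{The product formula and isogenies}

\begin{proof}[Proof of Theorem \ref{product}]
Fix $\sigma:K\hookrightarrow\CC_p$ and let $G$ be as in Section \ref{abelian}. Write $s=cs_0$, where $s_0$ generates $\bigwedge^g\omega_G$. Then $\|s\|_\sigma=|c|$. By \eqref{same}, Lemma \ref{scaling} and Theorem \ref{local}(1),
\begin{equation}\label{metric}
\|s\|_\sigma^{-1}=p^{\frac g{p-1}}\capa(\Lambda_\sigma(A),s).
\end{equation}
Substitute this identity and Lemma \ref{arch} into \eqref{height}.
\end{proof}

The same argument, together with $h\le2g$, gives for every $s$ and $n$
\begin{equation}\label{rate}
\bigl|\log\capa_n(\Lambda_\sigma(A),s)-\log\capa(\Lambda_\sigma(A),s)\bigr|\le\frac{2g(g+1)\log(pn)}n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{isogeny}]
Apply Theorem \ref{product} to $B$ with a form $s$ and to $A$ with $\phi^*s$, and identify the two spaces of differentials by $\phi^*$. At a complex place, $\phi^*\Lambda_\sigma(B)$ has index $\deg\phi$ in $\Lambda_\sigma(A)$. These places contribute $\frac12\log\deg\phi$ to $\hF(B)-\hF(A)$. If $p\nmid\deg\phi$, the two lattices coincide at every $\sigma:K\hookrightarrow\CC_p$. The remaining terms are those in the statement.
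\end{proof}

\subsection{Colmez-type formulae}
For $\sigma:M\hookrightarrow\CC_p$, let $\sigma\Phi:E\otimes\QQ_p\to\CC_p^g$ be the $\QQ_p$-linear extension of $x\mapsto(\sigma\varphi(x))_{\varphi\in\Phi}$.

\begin{proof}[Proof of Theorem \ref{CM}]
Let $\phi:A_{L'}\to A_L$ be the natural isogeny, which has degree $[L:L']$. By the theory of complex multiplication there is a number field $K$ with $M\subseteq K\subset\CC$ over which both varieties, their endomorphisms and $\phi$ are defined, and over which the reduction is semi-stable. The space $W$ of differentials on $A_{L'}$ has a basis $(\eta_\varphi)_{\varphi\in\Phi}$, where $E$ acts on $\eta_\varphi$ through $\varphi$.

The trace form identifies $H^1(A_{L'}(\CC),\QQ)$ with $E$ as an $E$-module. Under this identification, the integral cohomology of $A_{L'}$ is $L'^*$ and the pullback of that of $A_L$ is $L^*$.

Fix $\sigma:K\hookrightarrow\CC_p$, extend it to $\overline\QQ\subset\CC$, and choose a generator of $\ZZ_p(1)$. The Hodge--Tate map becomes an $E\otimes\QQ_p$-linear map $E\otimes\QQ_p\to W\otimes_\sigma\CC_p$. If it sends $1$ to $\sum\Omega_\varphi\eta_\varphi$, then it sends $x$ to $\sum\sigma\varphi(x)\,\Omega_\varphi\eta_\varphi$. Every $\Omega_\varphi$ is nonzero by (F3). With $u=\mathrm{diag}(\Omega_\varphi)$ we therefore have
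$$\Lambda_\sigma(A_{L'})=u\cdot\sigma\Phi(L'^*_p),\qquad\phi^*\Lambda_\sigma(A_L)=u\cdot\sigma\Phi(L^*_p).$$
By Lemma \ref{scaling}, $u$ cancels from the ratio of capacities. Theorem \ref{isogeny} becomes
\begin{equation}\label{CMlocal}
\hF(A_L)-\hF(A_{L'})=\frac12\log[L:L']+\frac1{[M:\QQ]}\sum_{p\mid[L:L']}\ \sum_{\sigma:M\hookrightarrow\CC_p}\log\frac{\capa\sigma\Phi(L^*_p)}{\capa\sigma\Phi(L'^*_p)}.
\end{equation}
By \eqref{rate} and Lemma \ref{scaling}, replacing $\capa$ by $\capa_n$ changes the right side by at most $\frac{4g(g+1)}n\sum_{p\mid[L:L']}\log(pn)$.

It remains to evaluate the sum with $\capa_n$. We may extend it to all primes, since $L_p^*=L_p'^*$ when $p\nmid[L:L']$. For a fractional ideal $\mathfrak a$ of $M$, put $|\sigma\mathfrak a|=\max_{x\in\mathfrak a}|\sigma x|$, so that $\prod_p\prod_\sigma|\sigma\mathfrak a|=(\mathrm{Nm}\,\mathfrak a)^{-1}$. As $L^*$ is dense in $L_p^*$, in the standard coordinates we have $V_n(\sigma\Phi(L_p^*))=|\sigma\mathfrak v_n(L^*)|$, and likewise for $L'^*$. So the last term of \eqref{CMlocal}, with $\capa_n$ in place of $\capa$, equals $\delta_n(L'^*)-\delta_n(L^*)$.
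\end{proof}

\begin{rem}\label{finite}
By \eqref{metric}, the contribution of a prime $p$ to the double sum term in \eqref{CMlocal} is an integer multiple of $(\log p)/[K:\QQ]$. By \eqref{rate}, it is therefore determined exactly by one sufficiently large $n$. The ideal $\mathfrak v_n(L)$ is also computable. Each determinant has degree at most $n$ in each $x_j$, so by finite differences it suffices to take the $x_j$ with coordinates in $\{0,\dots,n\}$ in a basis of $L$.
\end{rem}

\begin{exmp}[CM elliptic curves]
Let $E$ be imaginary quadratic with quadratic character $\chi$. Take $L'^*=\OO_E$ and $L^*=\ZZ+f\OO_E$, so that $A_L$ has CM by the order of conductor $f$. Let $m_r$ be the mean of $v_p(\sigma x)$ over $x\in\ZZ_p+p^r(\OO_E\otimes\ZZ_p)$. By \eqref{dimone}, a prime with $p^r\,\|\,f$ contributes $-(m_r-m_0)\log p$ to the last term of \eqref{CMlocal}.

If $p$ splits, then $m_r=1/(p-1)$ for all $r$. If $p$ is inert, then $m_0=1/(p^2-1)$, and if $p$ ramifies, then $m_0=1/(2(p-1))$. In these two cases, for $r\ge1$, the nonunits of the order of conductor $p^r$ have measure $1/p$ and form $p$ times the order of conductor $p^{r-1}$. So $m_r=(1+m_{r-1})/p$. In all three cases,
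$$m_r-m_0=(1-p^{-r})\Bigl(\frac1{p-1}-m_0\Bigr).$$
Hence
$$\hF(A_L)=\hF(A_{L'})+\frac12\sum_{p^r\|f}\Bigl(r-\frac{1-\chi(p)}{p-\chi(p)}\cdot\frac{1-p^{-r}}{1-p^{-1}}\Bigr)\log p,$$
which is the formula of Nakkajima and Taguchi \cite{NT}.
\end{exmp}

\end{document}
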